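\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3.4cm,vmargin=3.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\title{A rotation inequality for Hamiltonian diffeomorphisms, and growth bounds beyond the aspherical case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\renewcommand{\labelenumi}{(\roman{enumi})}
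\maketitle

\begin{abstract}
For a closed symplectic manifold whose first Chern class is a negative multiple of the symplectic class, we prove that the differential of the $n$-th iterate of any nontrivial Hamiltonian diffeomorphism has uniform norm at least $c\sqrt n/\log n$. This includes all smooth projective hypersurfaces of general type. The same bound holds on rational symplectic Calabi--Yau manifolds for maps with finitely many fixed points. Both results follow from an inequality which controls the Maslov rotation of a Hamiltonian diffeomorphism by its Lipschitz constant. It is an analogue, in all dimensions, of John's rotation theorem in the plane.
\end{abstract}

\tableofcontents

\section{Introduction and results}

\subsection{Overview}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2d$. The growth sequence of a diffeomorphism $f$ of $M$ is
$$\Gamma_n(f)=\max\Big(\max_M\|Df^n\|,\ \max_M\|Df^{-n}\|\Big)\,.$$
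The problem of finding restrictions on this sequence for natural classes of diffeomorphisms goes back to D'Ambra and Gromov \cite{DG}. Polterovich \cite[1.4.G]{P2} calls an increasing function $v\to\infty$ a \emph{growth bound} for a group of diffeomorphisms if every nontrivial element satisfies $\Gamma_n(f)\geq c_fv(n)$ with $c_f>0$. He proved that when $\pi_2(M)=0$, the Hamiltonian group $\Ham(M)$ has a growth bound determined by the geometry of the universal cover. It equals $\sqrt n$ for the standard tori, and can be as small as $\log n$. Rotations of $S^2$ show that the assumption on $\pi_2$ cannot simply be dropped.

We replace asphericity by a sign condition on the first Chern class.

\begin{thm}\label{thm_negative}
Assume that $c_1(M)=\kappa[\omega]$ in $H^2(M;\R)$ with $\kappa<0$. Then for every $f\in\Ham(M)$, $f\neq\id$, there is $c_f>0$ such that
\begin{equation}\label{eq_growth}
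\Gamma_n(f)\geq c_f\,\frac{\sqrt n}{\log n}\qquad\text{for all }n\geq2\,.
\end{equation}
\end{thm}

The theorem applies to a smooth hypersurface of degree at least $d+3$ in $\C P^{d+1}$, which is simply connected for $d\geq2$. As far as we know, a polynomial growth bound for the Hamiltonian group was not previously available on any closed simply connected manifold. The exponent depends neither on the dimension nor on the fundamental group, and nothing is assumed about the fixed points of $f$.

We do not obtain linear growth, which is the most one could hope for. The limitations of the method are listed in subsection \ref{sec_connection}.

The proof compares the rotation of $Df^n$ at two fixed points. Floer theory supplies two such points at which the rotations differ by a quantity of order $n$. The main step is to bound this difference by the \emph{first} derivative of $f^n$; this is theorem \ref{thm_main}. Its proof has two ingredients. We lift everything to the symplectization of a prequantization bundle, where arbitrarily small balls in $M$ are covered by balls of a fixed size. There we smooth a Lipschitz Hamiltonian, and use spectral invariants to show that the error, which is small in Hofer's sense, cannot hide much rotation.

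The remainder of this section states the inequality and its applications. Section \ref{sec_tools} sets up the geometry and the Floer-theoretic input; its outcome is proposition \ref{prop_small}. Section \ref{sec_proofs} contains the proofs of the theorems.

\subsubsection{Preliminaries and notations}

From now on we assume that $[\omega]$ is proportional to a rational class and that $c_1(M)=\kappa[\omega]$ in $H^2(M;\R)$ for some $\kappa\in\R$. If $\kappa\neq0$, the first condition follows from the second. Multiplying $\omega$ by a positive constant, which does not change $\Ham(M)$, we arrange that
$$[\omega]\text{ is integral}\qquad\text{and}\qquad\kappa\neq1\,.$$
We fix a compatible almost complex structure and the associated metric $g_M$. Metric balls are denoted by $B(x,\delta)$. All maps are smooth. Unless stated otherwise, constants denoted by $C$ or implicit in $O(\cdot)$ depend only on $M$ and on choices made once and for all.

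The vector field of a Hamiltonian $H_t$ is given by $\omega(X_H,\cdot)=dH_t$. A capped orbit is a pair $(\gamma,u)$, where $\gamma$ is a $1$-periodic orbit and $u$ is a disk bounded by it. Its action is
$$\cA_H(\gamma,u)=\int_0^1H_t(\gamma(t))\,dt+\int u^*\omega\,,$$
and $\Spec(H)$ is the set of all such numbers. The mean index $\Delta_H(\gamma,u)$ is normalized so that the loop $e^{2\pi it}$ in $\Sp(2)$ has mean index $2$. The Conley--Zehnder index of a nondegenerate maximum of a $C^2$-small function is $+d$. For a nondegenerate orbit the two indices differ by at most $d$ \cite{SZ}.

\subsection{The rotation function}

In subsection \ref{sec_rotation} we associate a smooth function $\theta_g\colon M\to\R$ to a Hamiltonian $H$ with time-$1$ map $g$. It counts the turns made by the complex determinant of the linearized flow, with a correction by the action.

\begin{prop}\label{prop_theta}
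The rotation function has the following properties.
\begin{enumerate}
\item Up to an additive constant, $\theta_g$ depends only on $g$.
\item $|\theta_{gh}(x)-\theta_g(h(x))-\theta_h(x)|\leq C$, where $gh$ is generated by the concatenation of the two Hamiltonians.
\item If $(\gamma,u)$ is a capped orbit of $H$ and $x=\gamma(0)$, then
$$\theta_g(x)=\tfrac12\Delta_H(\gamma,u)-\kappa\cA_H(\gamma,u)+O(1)\,.$$
\end{enumerate}
\end{prop}

The derivative of $\theta_g$ involves second derivatives of $g$. Indeed, a matrix-valued function can wind arbitrarily fast while staying bounded. Our main result says that the differential of a Hamiltonian diffeomorphism cannot do so.

\begin{thm}\label{thm_main}
There is a constant $C_0$ with the following property. For every $g\in\Ham(M)$, all $x,y\in M$ and every $\delta\in(0,\frac12]$ there exist $x'\in B(x,\delta)$ and $y'\in B(y,\delta)$ such that
$$|\theta_g(x')-\theta_g(y')|\leq C_0\,\Gamma_1(g)^2\log^2(1/\delta)\,.$$
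\end{thm}

\begin{rem}\label{rem_spiral}
Some logarithm is necessary. In a Darboux ball consider the spiral $z\mapsto e^{-ia\log|z|}z$, with $a\geq1$. Modify it so that it is a rigid rotation for $|z|$ of order $\delta$ and the identity near the boundary. The resulting map has $\Gamma_1$ of order $a$, and its rotation near the center exceeds that outside the ball by a quantity of order $a\log(1/\delta)$.
\end{rem}

\subsection{Applications}

\subsubsection{Periodic orbits and growth}

Let $f$ be generated by a $1$-periodic Hamiltonian $H$, and let $H^{\sharp k}$ be its $k$-fold concatenation. For a contractible $k$-periodic orbit $\gamma$ put
$$\nu(\gamma)=\frac1k\Big(\tfrac12\Delta_{H^{\sharp k}}(\gamma,u)-\kappa\cA_{H^{\sharp k}}(\gamma,u)\Big)\,.$$
This number does not depend on the capping $u$, and does not change when $\gamma$ is iterated.

\begin{thm}\label{thm_criterion}
If $f$ has two contractible periodic orbits with different values of $\nu$, then $f$ satisfies \eqref{eq_growth}.
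\end{thm}

Theorem \ref{thm_negative} and the next two results are deduced from this criterion.

\subsubsection{Calabi--Yau manifolds}

\begin{thm}\label{thm_CY}
Assume that $c_1(M)=0$ in $H^2(M;\R)$ and that $[\omega]$ is rational. Then every Hamiltonian diffeomorphism with finitely many fixed points satisfies \eqref{eq_growth}.
\end{thm}

\begin{exam}
The theorem covers polarized K3 surfaces and the quintic threefold. It also improves the known bound on some aspherical manifolds. Let $M$ be the product of a circle with the mapping torus of a hyperbolic matrix in $SL(2,\Z)$, and let $\omega=dx\wedge dy+dt\wedge d\varphi$. The universal cover contains loops of length $O(\log R)$ enclosing symplectic area $R^2$. The bound of \cite{P2} is therefore only logarithmic here.
\end{exam}

\subsubsection{Positively monotone manifolds}

For $\kappa>0$ there is no growth bound in general, because of circle actions. However, slow growth forces a uniform bound on spectral norms. Let $\|H\|_{\rm sp}$ denote the spectral norm of the path generated by $H$; see subsection \ref{sec_spectral}.

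\begin{coroll}\label{cor_positive}
Let $\kappa>0$. If $\|H^{\sharp k}\|_{\rm sp}>2d/\kappa$ for some $k\geq1$, then the time-$1$ map of $H$ satisfies \eqref{eq_growth}.
\end{coroll}

\subsection{Connection with existing results and limitations}\label{sec_connection}

The closest earlier work is Polterovich's \cite{P2}, from which we take the general scheme of the argument. He starts from two fixed points with different actions, provided by Schwarz \cite{Sch}. The difference is multiplied by $n$ under iteration, and he bounds it in terms of $\Gamma_n$ using a primitive of $\omega$ on the universal cover. When $\omega$ does not vanish on spheres there is no such primitive, and theorem \ref{thm_main} takes its place.

Linear growth is known on the $2$-torus \cite{PSi} and on symplectically hyperbolic manifolds \cite{P2}, \cite{Bae}. For cotangent bundles see \cite{FS}. General diffeomorphisms with a fixed point admit no growth bound at all \cite{PSo}.

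The rotation function itself is not new. It is built from the rotation quasi-morphism of the linear symplectic group \cite{BG}. Averages of such functions give Py's quasi-morphisms on monotone manifolds \cite{Py}. On loops it reduces to Polterovich's mixed action--Maslov invariant \cite{P1}. For $\kappa\neq0$ the number $\nu$ is, up to normalization, the augmented action used by Ginzburg and G\"urel \cite{GG}.

For bi-Lipschitz maps of the plane, bounds on rotation go back to John \cite{J}, and sharp forms are given in \cite{AIPS}. Those results are specific to two dimensions, where they are stronger than ours. The metric we put on the symplectization is modeled on complex hyperbolic space, whose relation to contact maps is familiar from the work of Kor\'anyi and Reimann \cite{KR}. The deformation argument in proposition \ref{prop_small} is a variant of the standard proof of the energy--capacity inequality; compare \cite{Sch}, \cite{U2}.

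Our results fall short of a complete picture in three respects.
\begin{enumerate}
\item Every closed symplectic manifold has Hamiltonian diffeomorphisms of linear growth \cite[1.4.C]{P2}, so a gap remains between \eqref{eq_growth} and the examples. It corresponds to the gap between the square in theorem \ref{thm_main} and the first power in remark \ref{rem_spiral}.
\item For the standard tori we do not improve on the bound $\sqrt n$ of \cite{P2}.
\item For $\kappa=0$ we need the two extra assumptions in theorem \ref{thm_CY}.
\end{enumerate}

\section{Rotation and spectral invariants on the symplectization}\label{sec_tools}

Subsections \ref{sec_linear}--\ref{sec_rotation} define the rotation function and estimate it. Subsections \ref{sec_cut} and \ref{sec_spectral} prepare the use of Floer theory. All of this material is elementary or known. It is combined in subsection \ref{sec_summary}.

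\subsection{Rotation of linear symplectic maps}\label{sec_linear}

Write $A\in\Sp(2k)$ as $A=A'+A''$, where $A'$ is complex linear and $A''$ is antilinear. Then $A'$ is invertible, and both $A'^{-1}A''$ and $A''A'^{-1}$ have norm less than $1$. For a path $A_t$, let $\rot(A_t)$ be the total change of $\frac1{2\pi}\arg\det_\C A'_t$. We have
$$(AB)'=A'(1+Z)B'\,,\qquad Z=A'^{-1}A''B''B'^{-1}\,,\qquad\|Z\|<1\,.$$
The eigenvalues of $1+Z$ lie in the right half-plane. Hence, for paths starting at the identity,
\begin{equation}\label{eq_qm}
|\rot(A_tB_t)-\rot(A_t)-\rot(B_t)|\leq k/4\,.
\end{equation}
The mean index is twice the homogenization of $\rot$, so that $|\frac12\Delta-\rot|\leq k/4$.

If $\dot A=SA$, then
\begin{equation}\label{eq_speed}
\Big|\frac d{dt}\log{\det}_\C A'\Big|=\big|\tr_\C(S'+S''A''A'^{-1})\big|\leq2k\|S\|\,.
\end{equation}
Note that this bound does not involve $\|A\|$.

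\subsection{The symplectization}

Let $\pi\colon P\to M$ be a principal $\R/\Z$-bundle with a connection form $\alpha$ such that $d\alpha=\pi^*\omega$. Let $R$ generate the circle action, and put $\xi=\ker\alpha\cong\pi^*TM$. Define
$$W=P\times(0,\infty)\,,\qquad\lambda=s\alpha\,,\qquad\Omega=d\lambda\,,$$
where $s$ is the second coordinate. The projection $W\to M$ is also denoted by $\pi$. We equip $W$ with the metric
$$g_W=\frac{ds^2}{s^2}+s^2\alpha^2+s\,\pi^*g_M\,.$$
It is compatible with $\Omega$. The corresponding almost complex structure is the given one on $\xi$, and sends $s\partial_s$ to $R/s$. We have $|\lambda|=1$ everywhere.

\subsubsection{A framing}

For a sufficiently divisible $m\geq1$, the number $m\kappa$ is an integer, and $(\det_\C TM)^{\otimes m}$ is isomorphic to a line bundle associated with $P$. Thus $(\det_\C\xi)^{\otimes m}$ has a unit section $\sigma$ with
\begin{equation}\label{eq_sigma}
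\sigma(p\cdot\tau)=e^{-2\pi im\kappa\tau}\sigma(p)\,,\qquad\tau\in\R/\Z\,.
\end{equation}
To check the sign, note that $\nabla\sigma=-2\pi im\kappa\,\alpha\otimes\sigma$ defines a connection over $M$ with Chern form $m\kappa\omega$. Together with $s\partial_s$, the section $\sigma$ gives a unit section $\sigma_W$ of $(\det_\C TW)^{\otimes m}$.

\subsubsection{Standard charts}

By compactness of $M$, we can choose a Darboux chart $\iota_x\colon\{|z|<r_0\}\to M$ centered at each $x$. For each pair $x,y$ we can also choose a Hamiltonian whose time-$1$ map $h_{xy}$ sends $x$ to $y$. We make these choices uniformly bounded in every $C^k$-norm. The charts $\iota_x$ and $h_{xy}\circ\iota_x$ will be called admissible.

Over an admissible chart, $P$ has a trivialization in which
$$\alpha=\alpha_0:=d\tau+\tfrac12\sum_i(x_i\,dy_i-y_i\,dx_i)\,.$$
It is unique up to a constant shift of $\tau$. The dilations
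$$\Lambda_t(z,\tau,s)=(e^tz,\ e^{2t}\tau,\ e^{-2t}s)$$
preserve $s\alpha_0$. They form the Hamiltonian flow of $Q=-2s\tau$. Put
$$V=\{|z|<r_0,\ |\tau|<\tfrac14,\ \tfrac12<s<6\}\,.$$
A \emph{standard chart} is an embedding $j\colon V\to W$ obtained by applying $\Lambda_{-t}$, for some $t\geq0$, followed by such a trivialization. It satisfies $j^*\lambda=s\alpha_0$. Every point of $\{s\geq1\}$ is the image of $(0,0,1)$ under some standard chart.

In a standard chart the metric reads
$$\frac{ds^2}{s^2}+s^2\alpha_0^2+s\sum g_{ik}(e^{-t}z)\,dz_i\,dz_k\,,$$
where $g_{ik}$ are the coefficients of $g_M$. Likewise, the almost complex structure on $\xi$ and the section $\sigma$ are given by their original coefficients, evaluated at $(e^{-t}z,e^{-2t}\tau)$. Since $t\geq0$, all derivatives of these objects are bounded uniformly in the chart.

In particular, on $\{s\geq1\}$ the injectivity radius is bounded below, and the curvature and its derivatives are bounded. The $C^k$-norms of functions on $W$ are taken with respect to $g_W$. They are uniformly equivalent to the norms computed in standard charts.

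\subsubsection{Smoothing and transport}

\begin{lemma}\label{lemma_smoothing}
There is $\rho_0>0$ with the following property. Let $0<\rho\leq\rho_0$, and let $H_t$ be a Hamiltonian with compact support in $\{s\geq3\}$ and with $|dH_t|\leq\ell$. Then there is a Hamiltonian $G_t$ with compact support in $\{s>2\}$ such that
$$|G_t-H_t|\leq\ell\rho\,,\qquad|dG_t|\leq C\ell\,,\qquad|\nabla^2G_t|\leq C\ell/\rho\,.$$
\end{lemma}

\begin{proof}
Let $\eta\geq0$ be a radial function of integral $1$, supported in the unit ball of $\R^{2d+2}$. On $\{s\geq1\}$ put
$$G_t(w)=\int_{T_wW}H_t(\exp_w\rho v)\,\eta(v)\,dv=\int_WH_t(w')\,k_\rho(w,w')\,dw'\,,$$
and extend by zero. For $\rho_0$ small, the assertion on the support and the first estimate are clear.

The kernel has integral $1$ in $w'$ and is supported where $\operatorname{dist}(w,w')\leq\rho$. By bounded geometry, $|\nabla_w^ik_\rho|\leq C\rho^{-i-2d-2}$ for $i=1,2$. Therefore
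$$|\nabla^iG_t(w)|=\Big|\int\big(H_t(w')-H_t(w)\big)\nabla^i_wk_\rho(w,w')\,dw'\Big|\leq C\ell\rho^{1-i}\,.\qedhere$$
\end{proof}

Let $H_t$ be a Hamiltonian on $M$ with flow $g_t$. The vector field of $s\,\pi^*H_t$ on $W$ is $X_H^{\rm hor}-H_tR$, where $X_H^{\rm hor}$ is the horizontal lift. Its flow $\wh g_t$ covers $g_t$ and preserves $s$, $\alpha$ and $R$. The differential $D\wh g_t$ acts as $Dg_t$ on $\xi$, and preserves the two vector fields $\partial_s$ and $R$. Consequently the time-$1$ map satisfies
\begin{equation}\label{eq_lift}
\wh g^*\lambda=\lambda\,,\qquad\|D\wh g^{\pm1}\|\leq\Gamma_1(g)\,.
\end{equation}

Fix a closed Darboux ball $D\subset V\cap\{4<s<5\}$. The next lemma moves a copy of $D$ from above a small ball in $M$ to above another one, in logarithmic time.

\begin{lemma}\label{lemma_transport}
Let $x,y\in M$ and $\delta\in(0,\frac12]$. There are a number $1\leq T\leq C\log(1/\delta)$, a standard chart $j$, and a Hamiltonian $S_t$, $t\in[0,T]$, with the following properties. The Hamiltonian has compact support in $\{s\geq3\}$ and satisfies $\|S_t\|_{C^2}\leq C$. Its flow $\Psi_t$ satisfies
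$$\pi(j(D))\subset B(x,\delta)\,,\qquad\pi(\Psi_T(j(D)))\subset B(y,\delta)\,.$$
\end{lemma}

\begin{proof}
Choose $T_0\leq C\log(1/\delta)$ so that every admissible chart maps $\{|z|<r_0e^{-T_0}\}$ into the $\delta$-ball about its center. Let $\beta$ be a function with compact support in $V\cap\{4<s<5\}$ which equals $1$ near $D$. The isotopy has three stages.

In a trivialization over $\iota_x$, put $j=\Lambda_{-T_0}$ and
$$S_t=(\beta Q)\circ\Lambda_{T_0-t}\,,\qquad0\leq t\leq T_0\,.$$
In the standard chart $\Lambda_{t-T_0}$ this is the fixed function $\beta Q$, so its $C^2$-norm is bounded. Since $Q$ is invariant under dilations, $S_t=Q$ near $\Lambda_{t-T_0}(D)$. Hence this stage carries $j(D)$ to $D$.

Next, apply the lift of the isotopy leading to $h_{xy}$. We multiply its Hamiltonian by a function of $s$ which is supported in $(3,6)$ and equals $1$ near $[4,5]$. This carries $D$ to the copy of $D$ in the induced trivialization over $h_{xy}\circ\iota_x$.

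Finally, run the first stage backwards in that trivialization. A reparametrization of time makes the concatenation smooth.
\end{proof}

\subsection{Rotation and action of isotopies}\label{sec_rotation}

Let $\Phi=\{\Phi_t\}$ be a symplectic isotopy of $W$ starting at the identity. We use the same letter for its endpoint. The $m$-th power of the determinant of $(D\Phi_t(w))'$ sends $\sigma_W(w)$ to a nonzero multiple of $\sigma_W(\Phi_t(w))$. Let $\theta_\Phi(w)$ be the total change of the argument of this multiple, divided by $2\pi m$.

This number depends only on the homotopy class of the isotopy with fixed endpoints. The computation leading to \eqref{eq_qm} gives
\begin{equation}\label{eq_cocycle}
|\theta_{\Phi\Psi}(w)-\theta_\Phi(\Psi(w))-\theta_\Psi(w)|\leq(d+1)/4\,.
\end{equation}

If $\Phi$ is generated by a compactly supported Hamiltonian $G_t$, we also put
$$a_\Phi(w)=\int\big(G_t+\lambda(X_G)\big)(\Phi_t(w))\,dt\,.$$
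This is the unique compactly supported primitive of $\Phi^*\lambda-\lambda$. Hence, using \eqref{eq_lift},
\begin{equation}\label{eq_action}
a_{\Phi\Psi}=a_\Phi\circ\Psi+a_\Psi\,,\qquad a_{\wh g^{-1}\Phi\wh g}=a_\Phi\circ\wh g\,.
\end{equation}

\begin{lemma}\label{lemma_bounds}
If $G_t$ has compact support in $\{s>1\}$, then
$$|a_\Phi|\leq C\int\|G_t\|_{C^1}\,dt\,,\qquad|\theta_\Phi|\leq C\int\|G_t\|_{C^2}\,dt\,.$$
\end{lemma}

\begin{proof}
The first estimate follows from $|\lambda|=1$. For the second, use the Hermitian connection $\nabla-\frac12J\nabla J$, where $\nabla$ is the Levi-Civita connection and $J$ the almost complex structure of $W$. Its torsion, and the covariant derivative of $\sigma_W$, are bounded on $\{s\geq1\}$.

In a parallel unitary frame along a trajectory, the linearized flow satisfies $\dot A=SA$ with $\|S\|\leq C\|G_t\|_{C^2}$. Relative to this frame, $\sigma_W$ turns at a rate at most $C\|G_t\|_{C^1}$. Now apply \eqref{eq_speed}.
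\end{proof}

For a lifted isotopy $\wh g_t$, the function $\theta_{\wh g}$ does not depend on $s$. By \eqref{eq_sigma} it is invariant under the circle action. We define $\theta_g$ by $\theta_{\wh g}=\theta_g\circ\pi$.

\begin{proof}[Proof of proposition \ref{prop_theta}]
Two lifts of $g$ preserving $\alpha$ differ by a constant rotation. So $e^{2\pi im\theta_g}$ is determined by $g$ up to a constant factor. Since $M$ is connected, (i) follows. Point (ii) is a special case of \eqref{eq_cocycle}.

For (iii), trivialize $P$ and $TM$ over the disk $u$. Along the lifted orbit we have $\alpha=-H_t\,dt$. By Stokes' theorem, the fiber coordinate changes by
$$-\int_0^1H_t(\gamma(t))\,dt-\int u^*\omega=-\cA_H(\gamma,u)\,.$$
By \eqref{eq_sigma}, the section $\sigma$ therefore makes $m\kappa\cA_H(\gamma,u)$ turns relative to the trivialization. Thus the rotation of the linearized flow in this trivialization is $\theta_g(x)+\kappa\cA_H(\gamma,u)$. It differs from $\frac12\Delta_H(\gamma,u)$ by at most $d/4$.
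\end{proof}

\subsection{Compactification}\label{sec_cut}

For an integer $b>1$, let $N_b$ be the closed symplectic manifold obtained from $P\times[1,b]$ by collapsing the circle orbits in the boundary, that is, by two symplectic cuts \cite{L}. It is the union of $P\times(1,b)$ and two symplectic submanifolds of codimension $2$, namely $Z_-$ at $s=1$ and $Z_+$ at $s=b$.

\begin{lemma}\label{lemma_cut}
Let $G$ have compact support in $P\times(1,b)$ and generate $\Phi$. Let $(\gamma,u)$ be a capped orbit of $G$ in $N_b$ with $w=\gamma(0)\in P\times(1,b)$, and put $k_\pm=u\cdot Z_\pm$. Then
\begin{align*}
\cA_G(\gamma,u)&=a_\Phi(w)-k_-+bk_+\,,\\
\tfrac12\Delta_G(\gamma,u)&=\theta_\Phi(w)+(1-\kappa)k_-+(1+\kappa)k_++O(1)\,,
\end{align*}
where the error is at most $(d+1)/4$. The symplectic form of $N_b$ takes integer values on spheres.
\end{lemma}

\begin{proof}
Homotope $u$ so that near each intersection point with $Z_\pm$ it is a small disk in a fiber of $N_b\to M$. Away from $Z_\pm$ the form $\lambda$ is a primitive of $\Omega$, and $\sigma_W$ trivializes $(\det_\C TN_b)^{\otimes m}$. It therefore suffices to compute the contributions of the small disks.

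The positively oriented fiber disk $\{1\leq s\leq s'\}$ has area $s'-1$. Its boundary runs in the direction of $R$, and the integral of $\lambda$ over it is $s'$. Relative to a frame over the disk, $s\partial_s$ turns once and $\sigma$ turns $-m\kappa$ times. So this disk contributes $-1$ to the action and $1-\kappa$ to the rotation.

The disk $\{s'\leq s\leq b\}$ has area $b-s'$. Its boundary runs in the direction of $-R$, and the integral of $\lambda$ is $-s'$. Here $s\partial_s$ turns once and $\sigma$ turns $m\kappa$ times. The contributions are $b$ and $1+\kappa$.

The error term comes from replacing $\rot$ by half the mean index. The same computation shows that a sphere has area $bk_+-k_-\in\Z$.
\end{proof}

\subsection{Spectral invariants}\label{sec_spectral}

Let $N$ be a closed symplectic manifold of dimension $2k$ whose symplectic form takes integer values on spheres. Let $c(H)$ be the spectral invariant of the fundamental class, with rational coefficients \cite{Sch}, \cite{Oh1}, \cite{FOOO}. We do not normalize Hamiltonians. Let $\overline H_t=-H_{1-t}$, and put $\|H\|_{\rm sp}=c(H)+c(\overline H)$. We need the following known properties.

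\begin{thm}\label{thm_spectral}
\begin{enumerate}
\item $|c(H)-c(K)|\leq\int_0^1\max|H_t-K_t|\,dt$, and $c$ is invariant under reparametrization of time.
\item The set $\Spec(H)$ has measure zero.
\item There is a capped orbit $(\gamma,u)$ with $\cA_H(\gamma,u)=c(H)$ and $0\leq\Delta_H(\gamma,u)\leq2k$.
\item If $F$ is autonomous and has no nonconstant periodic orbits of period at most $1$, then $c(F)=\max F$.
\item If the time-$1$ map of $H$ is not the identity, then $\|H\|_{\rm sp}>0$.
\end{enumerate}
\end{thm}

For (i) and (ii) see \cite{Oh1}, for (iv) see \cite{U2}, and for (v) see \cite{Oh2}.

We recall why (iii) holds for degenerate $H$. For a nondegenerate Hamiltonian, $c$ is the action of a capped orbit of Conley--Zehnder index $k$ \cite{Oh1}, \cite{U1}, whose mean index lies in $[0,2k]$. Approximate $H$ in $C^2$ by nondegenerate Hamiltonians, and pass to a subsequence along which these orbits converge. Their cappings differ from a fixed capping of the limit by spheres of bounded area and bounded Chern number. Both are integers, so they are constant along a further subsequence. Action and mean index then pass to the limit.

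We call an orbit as in (iii) a \emph{carrier}.

\subsection{Summary: isotopies of small Hofer length}\label{sec_summary}

The following statement is the only Floer-theoretic input in theorem \ref{thm_main}.

\begin{prop}\label{prop_small}
There are $\ve>0$ and $C$ with the following property. Let $\chi$ be an isotopy of $W$ generated by a Hamiltonian $K_t$ with compact support in $\{s>1\}$, such that
$$\int\max|K_t|\,dt\leq\ve\,.$$
Then for every standard chart $j$ there is $w\in j(D)$ such that
$$\chi(w)\in j(D)\qquad\text{and}\qquad|\theta_\chi(w)+(1-\kappa)a_\chi(w)|\leq C\,.$$
\end{prop}

\begin{proof}
Fix once and for all a nonzero function $F\geq0$ with compact support in the interior of $D$. Take it so $C^2$-small that it has no nonconstant periodic orbits of period at most $1$. Put $\ve=\frac13\max F$. We transplant $F$ to $W$ by $j$, keeping the notation. Its $C^2$-norm is bounded independently of $j$.

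Let $b$ be a large integer, to be specified at the end, such that $K$ and $F$ are supported in $P\times(1,b)$. We regard them as Hamiltonians on $N_b$. For $r\in[0,1]$, let $E^r$ be the concatenation which first runs $K$ and then runs $rF$ for unit time, reparametrized to $[0,1]$. Its time-$1$ map is $\phi_r\chi$, where $\phi_r$ is the time-$1$ map of $rF$. By theorem \ref{thm_spectral}(i),(iv), the function $r\mapsto c(E^r)$ is continuous and
$$|c(E^r)-r\max F|\leq\ve\,.$$
In particular it is not constant.

Suppose that a $1$-periodic orbit of $E^r$ starts at $w\notin j(D)$. Then $\chi(w)=\phi_r^{-1}(w)=w$, and during the second stage the orbit rests at a point where $F=0$. It is therefore also an orbit of $E^0$, with the same action for any capping. The values $c(E^r)$ fill an interval, while $\Spec(E^0)$ has measure zero. Hence, for some $r$, a carrier $(\gamma,u)$ of $E^r$ starts at a point $w\in j(D)$. Since $\phi_r$ preserves $j(D)$, we also have $\chi(w)\in j(D)$.

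The action and the mean index of this carrier are bounded by a constant independent of $b$ and $\chi$. By lemma \ref{lemma_bounds}, so are $a_{\phi_r}$ and $\theta_{\phi_r}$. Lemma \ref{lemma_cut}, together with \eqref{eq_cocycle} and \eqref{eq_action}, now gives
\begin{align*}
|a_\chi(w)-k_-+bk_+|&\leq C\,,\\
|\theta_\chi(w)+(1-\kappa)k_-+(1+\kappa)k_+|&\leq C\,.
\end{align*}
Eliminating $k_-$, we obtain
$$\Big|\theta_\chi(w)+(1-\kappa)a_\chi(w)+\big((1-\kappa)b+1+\kappa\big)k_+\Big|\leq C'\,,$$
where $C'$ is independent of $b$, $j$ and $\chi$.

The function $\theta_\chi+(1-\kappa)a_\chi$ has compact support and does not depend on $b$. Since $\kappa\neq1$, we may choose $b$ at the outset so that
$$|(1-\kappa)b+1+\kappa|>C'+\max_W|\theta_\chi+(1-\kappa)a_\chi|\,.$$
Then the integer $k_+$ must vanish, and the proposition follows.
\end{proof}

\section{Proofs}\label{sec_proofs}

\subsection{Main result}

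\begin{proof}[Proof of theorem \ref{thm_main}]
Put $L=\Gamma_1(g)\geq1$. Let $T$, $j$, $S_t$ and $\Psi_t$ be given by lemma \ref{lemma_transport}.

\emph{Step 1: smoothing.} Put $H_t=S_t\circ\wh g^{-1}$. It has compact support in $\{s\geq3\}$. By \eqref{eq_lift},
$$|H_t|\leq C\,,\qquad|dH_t|\leq C_1L\,.$$
We may assume that $C_1\geq\ve/\rho_0$, where $\ve$ is the constant of proposition \ref{prop_small}. Apply lemma \ref{lemma_smoothing} with
$$\rho=\frac\ve{C_1LT}\leq\rho_0\,.$$
We obtain a Hamiltonian $G_t$, $t\in[0,T]$, with
$$|G_t-H_t|\leq\ve/T\,,\qquad\|G_t\|_{C^1}\leq CL\,,\qquad\|G_t\|_{C^2}\leq CL^2T\,.$$
Let $\Phi_t$ be its flow. Lemma \ref{lemma_bounds} gives
\begin{equation}\label{eq_estimates}
|a_\Phi|\leq CLT\,,\qquad|\theta_\Phi|\leq CL^2T^2\,,\qquad|a_\Psi|+|\theta_\Psi|\leq CT\,.
\end{equation}

\emph{Step 2: the error.} The isotopy $\Phi'_t=\wh g^{-1}\Phi_t\wh g$ is generated by $G_t\circ\wh g$. Therefore
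$$\chi_t=(\Phi'_t)^{-1}\Psi_t$$
is generated by
$$K_t=(S_t-G_t\circ\wh g)\circ\Phi'_t=(H_t-G_t)\circ\wh g\circ\Phi'_t\,.$$
This Hamiltonian has compact support in $\{s>1\}$, and $\int_0^T\max|K_t|\,dt\leq\ve$. By \eqref{eq_action} and \eqref{eq_estimates}, we have $|a_\chi|\leq CLT$. Proposition \ref{prop_small} now provides a point $w\in j(D)$ such that
\begin{equation}\label{eq_point}
\chi(w)\in j(D)\,,\qquad|\theta_\chi(w)|\leq CLT\,.
\end{equation}

\emph{Step 3: comparison of rotations.} For all $t$ we have $\Phi_t\,\wh g\,\chi_t=\wh g\,\Psi_t$. Regard $\wh g$ as the class of the lifted isotopy. Then
$$\Phi\,\wh g\,\chi=\wh g\,\Psi$$
as homotopy classes of isotopies, since both sides are represented by the lifted isotopy followed by the path $\wh g\,\Psi_t$. Evaluating the rotation of both sides at $w$ and using \eqref{eq_cocycle}, we get
$$\theta_\Phi(\wh g\chi(w))+\theta_{\wh g}(\chi(w))+\theta_\chi(w)=\theta_{\wh g}(\Psi(w))+\theta_\Psi(w)+O(1)\,.$$
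Put $x'=\pi(\chi(w))$ and $y'=\pi(\Psi(w))$. By lemma \ref{lemma_transport} and \eqref{eq_point}, these points lie in $B(x,\delta)$ and $B(y,\delta)$ respectively. By \eqref{eq_estimates} and \eqref{eq_point},
$$|\theta_g(x')-\theta_g(y')|\leq CL^2T^2\leq C_0L^2\log^2(1/\delta)\,.\qedhere$$
\end{proof}

\subsection{Periodic orbits and growth}

To apply theorem \ref{thm_main} to $f^n$, we need to know $\theta_{f^n}$ on a ball of polynomially small radius about a fixed point. Below, $\theta_{f^n}$ is defined using $H^{\sharp n}$.

\begin{lemma}\label{lemma_near_fixed}
Let $\gamma$ be a contractible $1$-periodic orbit, and let $x=\gamma(0)$. Assume that the powers of $Df(x)$ are bounded. Then
$$\sup_{x'\in B(x,n^{-2})}\Big|\frac{\theta_{f^n}(x')}n-\nu(\gamma)\Big|\longrightarrow0\qquad\text{as }n\to\infty\,.$$
\end{lemma}

\begin{proof}
In a chart centered at $x$, use the norm $|z|_*=\sup_{i\geq0}|Df(x)^iz|$. Near the origin we have
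$$|f(z)|_*\leq|z|_*+C_f|z|_*^2\,,$$
where $C_f$ depends on $f$. Let $z\in B(x,n^{-2})$ with $n$ large. Induction on $i\leq n$ gives
$$|f^i(z)|_*\leq|z|_*(1+2C_f|z|_*)^i\leq2|z|_*\,.$$
So the first $n$ iterates of points of $B(x,n^{-2})$ tend to $x$ uniformly as $n\to\infty$.

Fix $k\geq1$ and put $q=\lfloor n/k\rfloor$. By proposition \ref{prop_theta}(ii),
$$\theta_{f^n}(x')=\sum_{i=0}^{q-1}\theta_{f^k}(f^{ik}(x'))+O(q)+O_{f,k}(1)\,.$$
As $n\to\infty$, the summands converge uniformly to $\theta_{f^k}(x)$. By proposition \ref{prop_theta}(iii), this equals $k\nu(\gamma)+O(1)$. The upper limit of the supremum in the lemma is therefore at most $C/k$. Now let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm_criterion}]
The ratio $\Gamma_{n+1}(f)/\Gamma_n(f)$ is bounded above and below. Hence \eqref{eq_growth} for an iterate of $f$ implies \eqref{eq_growth} for $f$. We may thus assume that both orbits $\gamma_1,\gamma_2$ have period $1$. Let $x,y$ be their starting points.

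Suppose that the powers of $Df(x)$ or of $Df(y)$ are unbounded. By the Jordan normal form they then grow at least linearly, and we are done.

Otherwise, apply theorem \ref{thm_main} to $g=f^n$ with $\delta=n^{-2}$. By lemma \ref{lemma_near_fixed},
$$n\,|\nu(\gamma_1)-\nu(\gamma_2)|-o(n)\leq4C_0\,\Gamma_n(f)^2\log^2n\,.$$
This gives \eqref{eq_growth} for large $n$. Since $\Gamma_n(f)\geq1$, it holds for all $n\geq2$ after decreasing $c_f$.
\end{proof}

\subsection{Monotone and Calabi--Yau manifolds}

Let $H$ generate $f$. Let $(\gamma_+,u_+)$ be a carrier of $H$. Let $(\gamma_-,u_-)$ be the capped orbit of $H$ obtained by reversing a carrier of $\overline H$. Reversal changes the signs of the action and of the mean index. Writing $\cA_\pm$ and $\Delta_\pm$ for the actions and mean indices of these two orbits, we have
$$\cA_+-\cA_-=\|H\|_{\rm sp}\,,\qquad-2d\leq\Delta_-\leq0\leq\Delta_+\leq2d\,.$$
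Therefore
\begin{equation}\label{eq_gap}
\nu(\gamma_+)-\nu(\gamma_-)=\tfrac12(\Delta_+-\Delta_-)-\kappa\|H\|_{\rm sp}\,.
\end{equation}

\begin{proof}[Proof of theorem \ref{thm_negative}]
For $\kappa<0$, the right-hand side of \eqref{eq_gap} is at least $|\kappa|\,\|H\|_{\rm sp}$. This is positive by theorem \ref{thm_spectral}(v). Apply theorem \ref{thm_criterion}.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor_positive}]
Use \eqref{eq_gap} for $H^{\sharp k}$. Its right-hand side is at most $2d-\kappa\|H^{\sharp k}\|_{\rm sp}<0$. Apply theorem \ref{thm_criterion}.
\end{proof}

For $\kappa=0$ we need one more result. An isolated capped orbit is a \emph{symplectically degenerate maximum} if its mean index is zero and its local Floer homology in degree $d$ is nonzero.

\begin{thm}[Ginzburg--G\"urel \cite{GG}]\label{thm_SDM}
Let $M^{2d}$ be closed, weakly monotone and rational. Suppose that $H$ has a symplectically degenerate maximum of action $a$. Then for every sufficiently small $\eta>0$ and all sufficiently large $k$ there is $\eta_k\in(0,\eta)$ such that
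$$HF_{d+1}^{(ka+\eta_k,\ ka+\eta)}(H^{\sharp k})\neq0\,.$$
\end{thm}

\begin{proof}[Proof of theorem \ref{thm_CY}]
Here $\nu$ is half the mean index per unit time, and $\nu(\gamma_-)\leq0$. By theorem \ref{thm_criterion}, it suffices to find a contractible periodic orbit of positive mean index.

The Floer homology of $H$ is nonzero in degree $d$, and all fixed points are isolated. Hence some capped $1$-periodic orbit has nonzero local Floer homology in degree $d$. Its mean index lies in $[0,2d]$; see \cite{GG}. If it is positive, we are done.

Otherwise this orbit is a symplectically degenerate maximum. Since $c_1(M)=0$, the manifold is weakly monotone, and theorem \ref{thm_SDM} applies. Thus, for some $k$, every sufficiently small nondegenerate perturbation of $H^{\sharp k}$ has a contractible orbit of Conley--Zehnder index $d+1$. Such an orbit has mean index at least $1$. The mean index is continuous and, in the present case, independent of the capping. Passing to the limit, we obtain a contractible $k$-periodic orbit of $H$ with mean index at least $1$.
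\end{proof}

\end{document}
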